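\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\title[Local spectra of singular integral operators]
{Connectedness of Local Spectra\\ of Singular Integral Operators\\ with Measurable Coefficients}
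\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a Carleson Jordan curve, $w$ a Muckenhoupt weight, and $P_\pm$ the Cauchy projections on $L^p(\Gamma,w)$, $1<p<\infty$. We prove that for every $a\in L^\infty(\Gamma)$ and every $t\in\Gamma$, the set of $\lambda$ for which
\[
(a-\lambda)P_++P_-
\]
is not locally invertible at $t$ is connected. For $L^2$ on the unit circle this is Douglas' conjecture on the spectra of local Toeplitz operators. The proof rests on a convexity theorem that holds in every continuous homomorphic image of the algebra of singular integral operators. We also treat localization over slowly oscillating and quasicontinuous functions, operators with a bi-Lipschitz shift, and convolution operators. In particular, the essential spectrum of every bounded Toeplitz operator on $H^p$ or $\ell^p$ is connected, which answers two questions of B\"ottcher and Silbermann.
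\end{abstract}

\subjclass[2020]{Primary 45E05; Secondary 47A10, 47A53, 47B35, 47G10}
\maketitle

\section{Introduction}

Fix $1<p<\infty$ and let $q$ be the conjugate exponent. Let $\Gamma$ be a counterclockwise oriented Carleson Jordan curve and let $w\in A_p(\Gamma)$ be a Muckenhoupt weight. The operator
\[
(Sf)(t):=\frac1{\pi i}\,\mathrm{p.v.}\!\int_\Gamma\frac{f(\tau)}{\tau-t}\,d\tau
\]
is then bounded on the space $X=L^p(\Gamma,w)$ with the norm $\|fw\|_p$, and $P_\pm:=(I\pm S)/2$ are complementary projections \cite[Chaps.~4 and~6]{BK}. For $a\in L^\infty:=L^\infty(\Gamma)$ put
\[
N(a):=aP_++P_-,\qquad T(a):=P_+aP_+|_{P_+X}.
\]
The singular integral operator $N(a)$ is invertible or Fredholm exactly when the Toeplitz operator $T(a)$ is. We write $\cB$ and $\cK$ for the bounded and the compact operators on $X$, and $\fA$ for the closed subalgebra of $\cB$ generated by $S$ and all $aI$ with $a\in L^\infty$.

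Let $\cC$ be a unital $C^*$-subalgebra of $L^\infty$ whose elements commute with $S$ modulo $\cK$, and let $M(\cC)$ be its maximal ideal space. The basic example is $\cC=C(\Gamma)$, with $M(\cC)=\Gamma$. Denote by $\Lambda$ the algebra of all operators commuting with $\cC$ modulo $\cK$. For $\xi\in M(\cC)$, let $\cJ_\xi$ be the closed two-sided ideal of $\Lambda$ generated by $\cK$ and all $cI$ with $c\in\cC$, $c(\xi)=0$. An operator in $\Lambda$ is \emph{locally invertible at $\xi$} if it is invertible modulo $\cJ_\xi$. The \emph{local spectrum} of $T(a)$ at $\xi$ is
\[
\spec_\xi T(a):=\{\lambda\in\mC: N(a-\lambda)\text{ is not locally invertible at }\xi\}.
\]
By the Allan--Douglas principle, the essential spectrum is the union of the local spectra.

Fredholm criteria are usually obtained by computing such local objects. For piecewise continuous coefficients the local spectra are circular arcs, horns and, in general, the leaves of B\"ottcher and Yu.~Karlovich \cite[Chap.~7]{BK}. For the operator $(aI-bW_\alpha)P_++(cI-dW_\alpha)P_-$ on $L^p(\mR_+)$, where $W_\alpha f=f\circ\alpha$ and the data oscillate slowly, a criterion was found by A.~Karlovich, Yu.~Karlovich and Lebre \cite{KKL1,KKL2}; see \cite{KKL3} for later developments. They compute a symbol on the fibers of the algebra of slowly oscillating functions, and the connectedness of these fibers \cite[Lemma~2.2]{KKL2} is an essential step in their proof of necessity.

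For merely measurable coefficients no symbol is available, even without a shift, and the question is which features of these answers persist. The classical results in this direction are global.

\begin{theorem}[{Widom \cite{W1,W2}, Douglas \cite[Chap.~7]{D1}}]\label{th:WD}
Let $\Gamma$ be the unit circle $\mT$, $w=1$, and $a\in L^\infty$. The spectrum of $T(a)$ is connected. If $p=2$, then so is its essential spectrum.
\end{theorem}

Douglas studied local Toeplitz operators on $H^2$ in \cite{D2} and conjectured that their spectra are always connected; see \cite{D3}. B\"ottcher and Silbermann \cite[Section~2.35]{BS} asked whether the essential spectrum on $H^p$ is connected for $p\ne2$, and whether Theorem~\ref{th:WD} has an analogue on $\ell^p$. To our knowledge these problems have remained open. We solve all three affirmatively.

It is convenient to work with pencils. Let $\Theta$ be a continuous unital homomorphism from $\fA$ into a unital Banach algebra $\fB$. For $a,b\in L^\infty$ put
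\[
\Sigma_\Theta(a,b):=\big\{\lambda\in\mC\cup\{\infty\}:\Theta(N(a-\lambda b))\text{ is not invertible in }\fB\big\},
\]
where $a-\infty b:=b$. We write $\Sigma_\xi$ and $\Sigma_{\rm ess}$ when $\Theta$ is the quotient map into $\Lambda/\cJ_\xi$ and $\cB/\cK$, respectively. Thus $\spec_\xi T(a)=\Sigma_\xi(a,1)$. Localization at a point $t\in\Gamma$ always refers to $\cC=C(\Gamma)$.

\begin{theorem}[Main result]\label{th:main}
Let $\Gamma$ be a Carleson Jordan curve, $w\in A_p(\Gamma)$, and $a,b\in L^\infty$. Then $\Sigma_t(a,b)$ is connected for every $t\in\Gamma$, and $\Sigma_{\rm ess}(a,b)$ is connected. In particular, all local spectra $\spec_tT(a)$ and the essential spectrum of $T(a)$ are connected.
\end{theorem}

The main tool is the following statement, in which $\Theta$ is arbitrary.

\begin{theorem}\label{th:convex}
Every connected component of the open set
\[
\cG_\Theta:=\{g\in L^\infty:\Theta(N(e^g))\text{ is invertible in }\fB\}
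\]
is convex.
\end{theorem}

On the circle we can localize more finely. Let $QC:=L^\infty\cap VMO$. For $t\in\mT$, let $SO_t$ consist of the bounded continuous functions on $\mT\setminus\{t\}$ whose oscillation on $\{\tau:r\le|\tau-t|\le2r\}$ tends to zero with $r$. Both are $C^*$-algebras, and $SO_t\subset QC$; see \cite{S1,S2}.

\begin{theorem}\label{th:circle}
Let $\Gamma=\mT$, $w\in A_p(\mT)$, $t\in\mT$, and $a,b\in L^\infty$.
\begin{enumerate}
\item[(a)] If $\Sigma_\Theta(a,b)$ is disconnected, then there is a characteristic function $\chi$ such that $\Theta(\chi I)$ is central in $\Theta(\fA)$ and differs from $0$ and $1$. In particular, $T(a)$ has connected spectrum in every irreducible representation of the $C^*$-algebra generated by all Toeplitz operators on $H^2$.
\item[(b)] If $\cC=QC$ or $\cC=SO_t$, then $\Sigma_\xi(a,b)$ is connected for every $\xi\in M(\cC)$.
\item[(c)] A subset of $\mC$ is the local spectrum at $t$ of some Toeplitz operator if and only if it is nonempty, compact and connected. The symbol can always be chosen in $SO_t$.
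\end{enumerate}
\end{theorem}

Thus measurable coefficients produce no local spectra beyond those produced by slowly oscillating ones.

Next consider the two-term operators
\[
N_\alpha(a):=aW_\alpha P_++P_-
\]
from the class of \cite{KKL1,KKL2}, with $P_\pm$ now formed on $\mR$ or on $\mR_+$. We drop slow oscillation of both the coefficient and the shift.

\begin{theorem}\label{th:shift}
Let $J=\mR$ or $J=\mR_+$, let $\alpha$ be an increasing bi-Lipschitz homeomorphism of $J$, and let $a,b\in L^\infty(J)$.
\begin{enumerate}
\item[(a)] The components of $\{g\in L^\infty(J):N_\alpha(e^g)\text{ is Fredholm on }L^p(J)\}$ are convex.
\item[(b)] The set of $\lambda\in\mC\cup\{\infty\}$ for which $N_\alpha(a-\lambda b)$ is not Fredholm is connected. For $J=\mR_+$, the point $\infty$ is included in this set by definition.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:convolution}
The spectrum and the essential spectrum of every bounded Toeplitz operator on $\ell^p(\mZ_+)$ are connected. The same holds for every Wiener--Hopf operator on $L^p(\mR_+)$ whose symbol is a Fourier multiplier on $L^p(\mR)$.
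\end{theorem}

The idea of following a factorization of $a-\lambda$ around a contour in the resolvent set is Widom's. In a local algebra there are no factors to follow. We replace them by conjugations with unimodular functions, which make sense in every homomorphic image of $\fA$. Together with the inverses of $\Theta(N(e^g))$, these conjugations define a holomorphic function on a tube domain, and Bochner's tube theorem gives Theorem~\ref{th:convex}. Holomorphic conjugation of a singular integral by exponentials goes back to Coifman, Rochberg and Weiss \cite{CRW}. For ordinary invertibility, Theorem~\ref{th:convex} reflects known factorization criteria (see \cite{R}) and the logarithmic convexity of $A_p$. For piecewise continuous coefficients it corresponds to the convexity of the indicator sets in \cite{BK}.

Section~\ref{sec:prelim} isolates the properties of $P_+$ that we need and recalls the local principle. Theorem~\ref{th:convex} is proved in Section~\ref{sec:convex}. In Section~\ref{sec:periods} we show that a disconnected spectrum forces a component of $\cG_\Theta$ to be periodic, and we study the possible periods. Theorems~\ref{th:main} and~\ref{th:circle} follow in Section~\ref{sec:local}. Section~\ref{sec:shift} deduces Theorem~\ref{th:shift} by conformal gluing. Section~\ref{sec:convolution} proves Theorem~\ref{th:convolution} by a formal power series version of Widom's argument, which does not use convexity.

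\section{Cauchy projections and localization}\label{sec:prelim}

\subsection{Cauchy projections}
To cover shifts as well, we use the following setting. Let $\Gamma\subset\mC$ be a Jordan curve of zero area, with interior $D_+$ and exterior $D_-$. We may assume $0\in D_+$. Let $\zeta$ be the coordinate function and let $\cR$ be the algebra of rational functions without poles on $\Gamma$. For $r\in\cR$, let $r_-$ be the sum of its principal parts at the poles in $D_+$, let $r_+:=r-r_-$, and let $\res r$ be the sum of its residues in $D_+$.

Let $\mu$ be a finite positive Borel measure with support $\Gamma$, and let $X$ be the space $L^p(\mu)$. We call $P\in\cB$ a \emph{Cauchy projection} if
\begin{enumerate}
\item[(C1)] $Pr=r_+$ for all $r\in\cR$;
\item[(C2)] there is $\varrho\in L^q(\mu)$, nonzero a.e., such that $\int r\varrho\,d\mu=\res r$ for all $r\in\cR$.
\end{enumerate}
The operator $P_+$ on $L^p(\Gamma,w)$ is an example, with $d\mu=w^p|d\tau|$ and $\varrho\,d\mu=d\tau/(2\pi i)$. \emph{We shall prove Theorems~\ref{th:main} and~\ref{th:convex} for every Cauchy projection.} The definitions of the introduction are understood with $P$ and $Q:=I-P$ in place of $P_\pm$, and with $L^\infty=L^\infty(\mu)$.

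By the Hartogs--Rosenthal theorem, $\cR$ is dense in $C(\Gamma)$. Hence $\cR$ is dense in $X$, and each $g\in L^\infty$ is the a.e.\ limit of a uniformly bounded sequence from $\cR$. It follows that $P^2=P$, that $X_+:=PX$ and $X_-:=QX$ are the closures of $\{r_+:r\in\cR\}$ and $\{r_-:r\in\cR\}$, and that $r_\pm X_\pm\subset X_\pm$.

Since $P(\zeta r)-\zeta Pr=\res r$, the commutator of $P$ and $\zeta I$ has rank one. Therefore $P$ commutes modulo $\cK$ with $\cR$, and hence with $C(\Gamma)$.

For $f\in X$ put
\[
\widehat f(z):=\int_\Gamma\frac{f\varrho}{\zeta-z}\,d\mu\qquad(z\notin\Gamma).
\]
By (C2), $\widehat r=r_+$ in $D_+$ and $\widehat r=-r_-$ in $D_-$. By density,
\begin{equation}\label{eq:hat}
\widehat f=0\ \text{ in }D_\mp,\qquad \widehat{r_\pm f}=r_\pm\widehat f\ \text{ in }D_\pm\qquad(f\in X_\pm,\ r\in\cR).
\end{equation}

\subsection{A commutator identity}
For $h\in L^\infty$ put $h_+:=Ph$. This function is in general unbounded. The next lemma is a form of the classical Poincar\'e--Bertrand identity, also known as Baxter's identity.

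\begin{lemma}\label{le:commutator}
If $h\in L^\infty$, $f\in X$ and $h_+f\in X$, then $h_+Pf\in X$ and
\begin{equation}\label{eq:commutator}
P(h_+f)-h_+Pf=PhQf.
\end{equation}
\end{lemma}

\begin{proof}
For $h\in\cR$, apply $P$ to the equality $h_+f=h_+Pf+hQf-h_-Qf$.

For $h,f\in L^\infty$, take $h^{(k)}\in\cR$ converging to $h$ boundedly a.e. Then $h^{(k)}_+\to h_+$ in $X$. The first and third terms of \eqref{eq:commutator} converge in $X$, and the second converges in measure. In the general case, apply the identity to $f\chi_{\{|f|\le k\}}$ and pass to the limit in the same way.
\end{proof}

\subsection{Conjugation by unimodular functions}\label{sub:conj}
Let $V\subset L^\infty$ be a complex subspace with a finite basis $h_1,\dots,h_n$. Define real functions $\varphi_1,\dots,\varphi_{2n}$ by
\[
(h_k)_+=\varphi_k+i\varphi_{n+k}\qquad(1\le k\le n),
\]
and write $z\cdot\varphi:=\sum z_k\varphi_k$ for $z\in\mC^{2n}$. For $h=\sum c_kh_k$ with $c\in\mC^n$, put
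\[
Z(h):=(ic,-c)\in\mC^{2n},\qquad\text{so that}\qquad iZ(h)\cdot\varphi=-h_+.
\]
The map $Z$ is complex linear, and $h\mapsto\operatorname{Im}Z(h)=(\operatorname{Re}c,-\operatorname{Im}c)$ is a real linear isomorphism of $V$ onto $\mR^{2n}$. Thus every point of $\mC^{2n}$ is uniquely of the form $x+Z(h)$ with $x\in\mR^{2n}$ and $h\in V$.

\begin{lemma}\label{le:analytic}
The function $E:\mR^{2n}\to\fA$ given by $E(x):=e^{ix\cdot\varphi}Pe^{-ix\cdot\varphi}I$ is real analytic in the operator norm, and
\begin{equation}\label{eq:derivative}
\sum_{k=1}^{2n}Z(h)_k\,\frac{\partial E}{\partial x_k}(0)=PhQ\qquad(h\in V).
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta_m$ be the characteristic function of $\{|\varphi|\le m\}$. The operator functions
\[
E_m(z):=(\eta_me^{iz\cdot\varphi})P(\eta_me^{-iz\cdot\varphi})I\qquad(z\in\mC^{2n})
\]
are entire.

Fix $h\in V$. By Lemma~\ref{le:commutator}, every product $A$ of factors $P$, $Q$, $hI$ preserves the subspace $\{f\in X:h_+f\in X\}$. On this subspace, $Ah_+I-h_+A$ is the sum of the products obtained from $A$ by replacing one factor $P$ by $PhQ$, or one factor $Q$ by $-PhQ$. Hence the $j$-fold commutator $A_j$ of $P$ with $h_+I$ is a sum of $j!$ signed products, each containing $j+1$ projections and $j$ factors $hI$. With $C:=\max(\|P\|,\|Q\|)$ we get
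\[
\|A_j\|\le j!\,C^{j+1}\|h\|_\infty^j,\qquad A_0=P,\quad A_1=PhQ.
\]
Since $\eta_mh_+$ is bounded,
\begin{equation}\label{eq:series}
E_m(Z(h))=(\eta_me^{-h_+})P(\eta_me^{h_+})I=\sum_{j\ge0}\frac1{j!}\,\eta_mA_j\eta_mI.
\end{equation}
Multiplication by a unimodular function is an isometry. Therefore $\|E_m(z)\|\le2C$ for all $m$ and all $z$ in the open set
\[
\{x+Z(h):x\in\mR^{2n},\ \|h\|_\infty<1/(2C)\}.
\]

If $f\in\eta_kX$ and $v\in\eta_kX^*$, then $\langle E_m(z)f,v\rangle$ does not depend on $m\ge k$. As $k$ varies, such $f$ and $v$ are dense. So on the above set $E_m$ converges in the weak operator topology to a bounded weakly holomorphic function, which is then holomorphic in norm. On $\mR^{2n}$ this function equals $E$, and its Taylor coefficients at real points lie in the closed algebra $\fA$. Finally, \eqref{eq:derivative} is given by the linear term of \eqref{eq:series}.
\end{proof}

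\subsection{Localization}
Let $\cC$ and $\Lambda$ be as in the introduction. A regularizer of a Fredholm operator from $\Lambda$ again lies in $\Lambda$, so the local principle takes the following form.

\begin{theorem}[{Allan--Douglas, \cite[Theorem~1.35]{BS}}]\label{th:AD}
An operator in $\Lambda$ is Fredholm if and only if it is locally invertible at every $\xi\in M(\cC)$.
\end{theorem}

For a closed set $U\subset M(\cC)$, let $\cJ_U$ be the closed two-sided ideal of $\Lambda$ generated by $\cK$ and the elements of $\cC$ that vanish on $U$. Since $\cC$ is central modulo $\cK$,
\begin{equation}\label{eq:cutoff}
c\cJ_U\subset\cK\quad\text{and}\quad\cJ_UcI\subset\cK\qquad\text{if $c\in\cC$ vanishes outside $U$.}
\end{equation}

\begin{lemma}\label{le:persist}
If all operators of a norm compact subset of $\Lambda$ are locally invertible at $\xi$, then there is a closed neighborhood $U$ of $\xi$ such that all of them are invertible modulo $\cJ_U$. In particular, they are locally invertible at each point of $U$.
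\end{lemma}

\begin{proof}
The ideal $\cJ_\xi$ is the closure of the directed union of the ideals $\cJ_U$ over closed neighborhoods $U$ of $\xi$. If $AB-I$ and $BA-I$ lie in $\cJ_\xi$, then their distances to some $\cJ_U$ are less than $1$. So $A$, and every operator close to $A$, is invertible modulo $\cJ_U$. Compactness finishes the proof.
\end{proof}

Douglas forms his local algebras inside the Toeplitz $C^*$-algebra on $H^2$ rather than inside $\Lambda$. This gives the same local spectra. Indeed, by \eqref{eq:cutoff} each $A\in\cJ_t$ is, modulo $\cK$, a limit of operators $(1-c)A$ with $c(t)=1$. Hence his local algebra embeds in the corner of $\Lambda/\cJ_t$ cut out by $P_+$, and unital $C^*$-subalgebras are inverse closed.

\section{Convexity}\label{sec:convex}

\subsection{Invertibility in terms of an idempotent}
Fix $\Theta:\fA\to\fB$ and put $\pp:=\Theta(P)$, $\qq:=\Theta(Q)$. In formulas in $\fB$ we abbreviate $\Theta(aI)$ to $a$. We have
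\[
N(a)=(PaP+Q)(I+QaP),\qquad(I+QaP)^{-1}=I-QaP.
\]
Thus $g\in\cG_\Theta$ if and only if $\pp e^g\pp+\qq$ is invertible. For such $g$ define
\[
\Pi(g):=(\pp e^g\pp+\qq)^{-1}\pp e^g.
\]
When $\Theta$ is the inclusion of $\fA$ in $\cB$, this is the projection onto $X_+$ along $e^{-g}X_-$. The function $\Pi$ is holomorphic on $\cG_\Theta$, and differentiation gives
\begin{equation}\label{eq:dPi}
\frac{d}{ds}\Pi(g+sh)\Big|_{s=0}=\Pi(g)\,h\,(1-\Pi(g))\qquad(h\in L^\infty).
\end{equation}

\begin{lemma}\label{le:idempotent}
A function $g\in L^\infty$ belongs to $\cG_\Theta$ if and only if some $\Pi\in\fB$ satisfies
\begin{equation}\label{eq:four}
\Pi\pp=\pp,\qquad\pp\Pi=\Pi,\qquad\Pi e^{-g}\qq=0,\qquad\pp e^g\Pi=\pp e^g.
\end{equation}
For $g\in\cG_\Theta$ one can take $\Pi=\Pi(g)$.
\end{lemma}

\begin{proof}
The element $\Pi(g)$ satisfies \eqref{eq:four} because $\pp e^g\pp+\qq$ commutes with $\pp$. Conversely, \eqref{eq:four} yields
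\[
(\pp e^g\pp)(\Pi e^{-g}\pp)=\pp e^g\Pi e^{-g}\pp=\pp,\qquad
(\Pi e^{-g}\pp)(\pp e^g\pp)=\Pi e^{-g}e^g\pp=\pp.
\]
Hence $\Pi e^{-g}\pp+\qq$ is the inverse of $\pp e^g\pp+\qq$.
\end{proof}

\subsection{A holomorphic function on a tube}
Let $V$, $\varphi$ and $Z$ be as in Section~\ref{sub:conj}. The formula
\[
\sigma_x(B):=e^{ix\cdot\varphi}Be^{-ix\cdot\varphi}\qquad(x\in\mR^{2n},\ B\in\fB)
\]
defines a group of automorphisms of $\fB$ with $\|\sigma_x\|\le\|\Theta\|^2$. Let $G$ be a component of $\cG_\Theta\cap V$. Then $\mR^{2n}+Z(G)$ is the tube over the connected open set $\operatorname{Im}Z(G)$.

\begin{lemma}\label{le:tube}
The function
\begin{equation}\label{eq:F}
F(x+Z(g)):=\sigma_x(\Pi(g))\qquad(x\in\mR^{2n},\ g\in G)
\end{equation}
is holomorphic on $\mR^{2n}+Z(G)$.
\end{lemma}

\begin{proof}
The elements $B$ for which $x\mapsto\sigma_x(B)$ is of class $C^1$ form an inverse closed subalgebra of $\fB$. It contains the multiplication operators, which are fixed by $\sigma_x$. It contains $\pp$ by Lemma~\ref{le:analytic}, and so it contains every $\Pi(g)$. On this subalgebra define derivations
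\[
\delta_zB:=\sum_{k=1}^{2n}z_k\frac{\partial}{\partial x_k}\sigma_x(B)\Big|_{x=0}\qquad(z\in\mC^{2n}),
\]
which depend complex linearly on $z$.

Fix $g\in G$ and $h\in V$, and write $\Pi=\Pi(g)$, $\delta=\delta_{Z(h)}$. By \eqref{eq:derivative}, $\delta\pp=-\delta\qq=\pp h\qq$. Applying $\delta$ to the first and third identities in \eqref{eq:four}, we find
\[
(\delta\Pi)\pp=(1-\Pi)\pp h\qq=0,\qquad
(\delta\Pi)e^{-g}\qq=\Pi e^{-g}\pp h\qq=\Pi he^{-g}\qq.
\]
The other two identities give $\Pi=\pp\Pi$ and $1-\Pi=e^{-g}\qq e^g(1-\Pi)$. Consequently,
\[
\delta\Pi=(\delta\Pi)\pp\Pi+(\delta\Pi)e^{-g}\qq e^g(1-\Pi)=\Pi h(1-\Pi),
\]
which is the right-hand side of \eqref{eq:dPi}.

The element $\sigma_x(\Pi(g))$ is obtained from the formula for $\Pi(g)$ by substituting $\sigma_x(\pp)$ and $1-\sigma_x(\pp)$ for $\pp$ and $\qq$. Hence $F$ is of class $C^1$. Its derivative at $x+Z(g)$ in the direction $y+Z(h)$, where $y\in\mR^{2n}$, equals
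\[
\sigma_x\big(\delta_y\Pi+\Pi h(1-\Pi)\big)=\sigma_x\big(\delta_{y+Z(h)}\Pi\big).
\]
This is complex linear in $y+Z(h)$, so $F$ is holomorphic.
\end{proof}

\subsection{Proof of Theorem~\ref{th:convex}}
We use the following classical result.

\begin{theorem}[{Bochner; see \cite[Theorem~2.5.10]{H}}]\label{th:Bochner}
Let $\Omega\subset\mR^m$ be open and connected. Every holomorphic function on $\mR^m+i\Omega$ extends holomorphically to $\mR^m+i\operatorname{conv}\Omega$.
\end{theorem}

The theorem also holds for $\fB$-valued functions. Indeed, the scalar extension operator is continuous by the open mapping theorem. Applying it to $\ell\circ F$ for all $\ell\in\fB^*$ gives a holomorphic extension with values in $\fB^{**}$. Its image in $\fB^{**}/\fB$ vanishes on an open set, hence everywhere.

Let $g_0$ and $g_1$ lie in one component of $\cG_\Theta$. Join them by a polygonal path in $\cG_\Theta$, and let $V$ be a finite-dimensional subspace containing its vertices. The path lies in a component $G$ of $\cG_\Theta\cap V$. By Lemma~\ref{le:tube} and Theorem~\ref{th:Bochner}, $F$ extends holomorphically to $\mR^{2n}+Z(\operatorname{conv}G)$.

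The function $g\mapsto F(Z(g))$ is holomorphic on $\operatorname{conv}G$ and satisfies \eqref{eq:four} on $G$. By the identity theorem it satisfies \eqref{eq:four} on $\operatorname{conv}G$. Lemma~\ref{le:idempotent} now gives $\operatorname{conv}G\subset\cG_\Theta$. In particular, the segment $[g_0,g_1]$ lies in $\cG_\Theta$. \qed

\section{Periods}\label{sec:periods}

\subsection{Disconnected spectra produce periods}
A characteristic function $\chi\in L^\infty$ will be called a \emph{period} of $\Theta$ if, for some $g$, the functions $g$ and $g+2\pi i\chi$ belong to the same component of $\cG_\Theta$.

\begin{lemma}\label{le:split}
If $\Sigma_\Theta(a,b)$ is disconnected, then $\Theta$ has a period $\chi$ with $\Theta(\chi I)\notin\{0,1\}$.
\end{lemma}

\begin{proof}
For a constant $c\neq0$ we have $N(ca)=N(a)N(c)$, and $N(c)$ is invertible in $\fA$. So multiplying a coefficient by $c$ does not affect invertibility. In particular, $\Sigma_\Theta(a,b)$ is closed in the Riemann sphere. Since it is disconnected, there is a smooth Jordan curve $\gamma\subset\mC$ disjoint from it whose interior $\Omega_1$ and exterior $\Omega_2\ni\infty$ both meet it. Fix finite points $\lambda_j\in\Omega_j$ and put
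\begin{equation}\label{eq:m}
m_1(\lambda):=a-\lambda b,\qquad m_2(\lambda):=\frac{a-\lambda b}{\lambda_1-\lambda}.
\end{equation}
The function $m_j$ is holomorphic near $\overline{\Omega}_j$, and $m_2(\infty)=b$.

Approximate $a,b$ uniformly by simple functions $a_k,b_k$ such that $b_k$ does not vanish and $a_k/b_k$ takes no value on $\gamma$. Let $m_{j,k}$ be the corresponding functions \eqref{eq:m}. For large $k$ the inverses of $\Theta(N(m_{j,k}(\lambda)))$ exist on $\gamma$ and are uniformly bounded there. Suppose that, for some $j$ and infinitely many $k$, they existed throughout $\Omega_j$. By the maximum principle they would be uniformly bounded in $\Omega_j$, and the limit $\Theta(N(m_j(\lambda)))$ would be invertible throughout $\Omega_j$. This is not the case. Hence we may replace $a,b$ by $a_k,b_k$ with a large $k$, keeping all the stated properties of $\gamma$.

Let $\chi$ be the characteristic function of $\{a/b\in\Omega_1\}$. As $\lambda$ goes once around $\gamma$, a continuous branch of $\log(a-\lambda b)$ describes a path in $\cG_\Theta$ from some $g$ to $g+2\pi i\chi$. So $\chi$ is a period.

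Suppose $\Theta(\chi I)\in\{0,1\}$. If $\Theta(\chi I)=0$, redefine $a$ as $\lambda_2b$ on $\{\chi=1\}$ and put $j=1$. If $\Theta(\chi I)=1$, redefine $a$ as $\lambda_1b$ on $\{\chi=0\}$ and put $j=2$. This does not change $\Theta(aI)$, and now $m_j(\lambda)$ has no zeros for $\lambda\in\overline\Omega_j$. Therefore $m_j(\lambda)=e^{g(\lambda)}$, where $g$ is holomorphic near $\overline\Omega_j$ and takes values in a finite-dimensional space of simple functions.

The connected set $g(\gamma)$ lies in one component of $\cG_\Theta$. The maximum principle, applied to real parts of linear functionals, shows that $g(\Omega_j)\subset\operatorname{conv}g(\gamma)$. By Theorem~\ref{th:convex}, $g(\Omega_j)\subset\cG_\Theta$. Thus $\Omega_j$ does not meet $\Sigma_\Theta(a,b)$, a contradiction.
\end{proof}

\subsection{An application of Liouville's theorem}

\begin{lemma}\label{le:Liouville}
Let $\chi$ be a period of $\Theta$.
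\begin{enumerate}
\item[(a)] The element $\Theta(N(e^{is\chi}))$ is invertible for every $s\in\mR$.
\item[(b)] If $P=P_+$ on $L^p(\mT,w)$, then $\Theta(\chi I)$ commutes with $\Theta(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\chi\ne0$. Translation by $2\pi i\chi$ permutes the components of $\cG_\Theta$, so it preserves the component containing $g$ and $g+2\pi i\chi$. By Theorem~\ref{th:convex}, that component contains the whole line $g+i\mR\chi$.

Take a finite-dimensional space $V$ containing $g$, with first basis vector $h_1=\chi$. Let $\ee_1,\dots,\ee_{2n}$ be the standard basis of $\mR^{2n}$. Then
\begin{equation}\label{eq:Zchi}
Z(is\chi)=-s\ee_1-is\ee_{n+1}\qquad(s\in\mR).
\end{equation}
Let $F$ be the function \eqref{eq:F} for the component of $\cG_\Theta\cap V$ containing $g$. For real $x$ and $s$,
\[
F\big(Z(g)+(x-is)\ee_{n+1}\big)=\sigma_{s\ee_1+x\ee_{n+1}}\big(\Pi(g+is\chi)\big).
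\]
The left-hand side is an entire function of $x-is$. The right-hand side is bounded, because $\Pi(g+is\chi)$ is continuous and periodic in $s$. By Liouville's theorem both sides are constant. Taking $s=0$, we see that $u:=e^{ix\varphi_{n+1}}$ commutes with $\Pi:=\Pi(g)$ for every real $x$. By \eqref{eq:four},
\[
\qq u\pp=\qq u\Pi\pp=\qq\Pi u\pp=0,\qquad
\pp u\qq=\pp e^g\Pi ue^{-g}\qq=\pp e^gu\Pi e^{-g}\qq=0.
\]
Hence $\sigma_{x\ee_{n+1}}(\pp)=\pp$ for all real $x$.

Now let $F_0$ be the function \eqref{eq:F} for the component of $\cG_\Theta\cap V$ containing $0$. On $\mR^{2n}$ it equals $y\mapsto\sigma_y(\pp)$. So $\partial F_0/\partial z_{n+1}$ vanishes on $\mR^{2n}$, and therefore identically. By \eqref{eq:Zchi},
\begin{equation}\label{eq:orbit}
\Pi(is\chi)=\sigma_{-s\ee_1}(\pp)\qquad\text{for small real }s.
\end{equation}
By Lemma~\ref{le:analytic}, the right-hand side is real analytic on all of $\mR$. It therefore satisfies \eqref{eq:four}, with $is\chi$ in place of $g$, for all real $s$. Lemma~\ref{le:idempotent} gives (a).

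On the circle, $\varphi_1=\operatorname{Re}P_+\chi$ differs from $\chi/2$ by a constant. So \eqref{eq:orbit} reads $\Pi(is\chi)=e^{-is\chi/2}\pp e^{is\chi/2}$. Differentiating at $s=0$ and using \eqref{eq:dPi}, we obtain
\[
2\pp\chi\qq=\pp\chi-\chi\pp=\pp\chi\qq-\qq\chi\pp.
\]
Thus $\pp\chi\qq=\qq\chi\pp=0$, which is (b).
\end{proof}

\subsection{Periods are locally constant}

\begin{lemma}\label{le:constant}
Let $\chi$ be a characteristic function and $t\in\Gamma$. If $N(e^{is\chi})$ is locally invertible at $t$ for all $s\in\mR$, then $\chi$ is a.e.\ constant in a neighborhood of $t$.
\end{lemma}

\begin{proof}
The operators $N(e^{is\chi})$ form a compact set. By Lemma~\ref{le:persist}, they are locally invertible at all points of a neighborhood of $t$. Choose a real function $c\in C(\Gamma)$ supported in this neighborhood and equal to $2\pi$ on an open arc $\Gamma_0\ni t$. Put $g:=ic\chi$.

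For $\tau\in\Gamma$ and $s\in\mR$, the operator $N(e^{sg})$ coincides with $N(e^{isc(\tau)\chi})$ modulo $\cJ_\tau$. By Theorem~\ref{th:AD}, it is Fredholm for all real $s$, and hence for all $s$ in a connected complex neighborhood $\Omega$ of $[0,1]$. It is invertible for $s=0$. By the analytic Fredholm theorem, it is invertible for $s$ outside a closed discrete subset of $\Omega$. The complement of that subset is connected, and its convex hull contains $\Omega$. Theorem~\ref{th:convex}, applied to the inclusion $\fA\subset\cB$, shows that $N(e^{sg})$ is invertible for all $s\in[0,1]$.

Let $\Pi_s$ be the projection onto $X_+$ along $e^{-sg}X_-$, and put
\[
u_s:=(Pe^{sg}P+Q)^{-1}1\in X_+,\qquad v_s:=e^{sg}u_s\in1+X_-,\qquad
H_s:=1+\widehat{u}_s-\widehat{v}_s.
\]
By \eqref{eq:hat}, $H_s=\widehat u_s$ in $D_+$ and $H_s=1-\widehat v_s$ in $D_-$. For $h\in L^\infty$ put
\[
L_sh:=\Pi_s(hu_s)+e^{sg}(I-\Pi_s)(hu_s).
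\]
If $r\in\cR$, then $ru_s=r_+u_s+e^{-sg}r_-v_s$ with $r_+u_s\in X_+$ and $r_-v_s\in X_-$. Hence $L_sr=r_+u_s+r_-v_s$, and \eqref{eq:hat} gives $\widehat{L_sr}=\widehat rH_s$ in both $D_+$ and $D_-$. By bounded a.e.\ approximation, $\widehat{L_sg}=\widehat gH_s$.

Differentiating the definitions of $u_s$ and $v_s$, we get
\[
\partial_su_s=-\Pi_s(gu_s),\qquad\partial_sv_s=e^{sg}(I-\Pi_s)(gu_s).
\]
Thus $\partial_sH_s=-\widehat{L_sg}=-\widehat gH_s$. Since $H_0=1$, it follows that $H_1=e^{-\widehat g}$ off $\Gamma$.

On $\Gamma_0$ we have $e^g=1$, so $u_1-v_1$ vanishes there. Therefore $e^{-\widehat g}=H_1$ extends holomorphically across $\Gamma_0$. The same argument applies to $-g$, so the extension has no zeros. Choose a small simply connected open neighborhood $O$ of $t$ in $\mC$ such that $O\cap\Gamma\subset\Gamma_0$ and both sets $O\cap D_\pm$ are connected; this is possible by the Schoenflies theorem. Then there are a function $\psi$ holomorphic in $O$ and integers $k_\pm$ such that
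\[
\widehat g=\psi+2\pi ik_\pm\quad\text{in }O\cap D_\pm.
\]
Put $f:=g-2\pi i(k_+-k_-)$. Since $\widehat1$ equals $1$ in $D_+$ and $0$ in $D_-$, we have $\widehat f=\psi+2\pi ik_-$ in $O\setminus\Gamma$, which has full area in $O$. The Cauchy transform $\widehat f$ is locally integrable, and $\bar\partial\widehat f=-\pi f\varrho\mu$ in the sense of distributions. So $f\varrho=0$ a.e.\ on $O\cap\Gamma$. By (C2), $\chi=k_+-k_-$ a.e.\ on this set.
\end{proof}

\section{Connectedness of local spectra}\label{sec:local}

\subsection{Proof of Theorem~\ref{th:main}}
Let $\Theta$ be the quotient map into $\Lambda/\cJ_t$. By Lemmas~\ref{le:Liouville}(a) and~\ref{le:constant}, every period $\chi$ of $\Theta$ is constant near $t$. Hence $\Theta(\chi I)\in\{0,1\}$. By Lemma~\ref{le:split}, $\Sigma_t(a,b)$ is connected.

Now let $\Theta$ be the quotient map into $\cB/\cK$, and let $\chi$ be a period. By Lemma~\ref{le:Liouville}(a), the operators $N(e^{is\chi})$ are Fredholm, so they are locally invertible everywhere. By Lemma~\ref{le:constant}, $\chi$ is a.e.\ constant near each point. As $\Gamma$ is connected and $\mu$ has full support, $\chi$ is constant. By Lemma~\ref{le:split}, $\Sigma_{\rm ess}(a,b)$ is connected. \qed

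\subsection{Finer localizations on the circle}
In the rest of this section $X=L^p(\mT,w)$ and $P=P_+$.

\begin{lemma}\label{le:QC}
A function $a\in L^\infty$ commutes with $P$ modulo $\cK$ if and only if $a\in QC$.
\end{lemma}

\begin{proof}
The commutator is compact if and only if $QaP$ and $PaQ$ are. Compactness of $QaP$ means compactness of the map $X_+\to X/X_+$, $f\mapsto af+X_+$. Multiplication by an outer function of modulus $w$ identifies this map with the corresponding map $H^p\to L^p/H^p$. By Hartman's theorem \cite[Theorem~2.54]{BS}, it is compact if and only if $a\in H^\infty+C$. Likewise, $PaQ$ is compact if and only if $\bar a\in H^\infty+C$. These two conditions together are equivalent to $a\in QC$ by \cite{S1}.
\end{proof}

\begin{lemma}\label{le:SO}
If $c\in SO_t$, $\chi$ is a characteristic function, and $c\chi\in QC$, then $c\chi\in SO_t$.
\end{lemma}

\begin{proof}
A characteristic function with vanishing mean oscillation on an arc is a.e.\ constant there, since otherwise it has mean $1/2$ on arbitrarily short subarcs. Hence $\chi=c^{-1}(c\chi)$ is locally constant on $\{\tau\ne t:c(\tau)\neq0\}$, and $c\chi$ is continuous on $\mT\setminus\{t\}$.

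For small $r$, the set $\{\tau:r\le|\tau-t|\le2r\}$ consists of two arcs. If $c$ has a zero in this set, then $c\chi=o(1)$ on it. Otherwise $\chi$ is constant on each arc, so the oscillation of $c\chi$ on each arc is $o(1)$. The means of $c\chi$ over the two arcs differ by $o(1)$ because $c\chi\in VMO$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:circle}(a) and (b)]
(a) The first assertion follows from Lemmas~\ref{le:split} and~\ref{le:Liouville}(b). For $p=2$ and $w=1$, the Toeplitz $C^*$-algebra is the corner $P\fA P$. Every irreducible representation of this corner is the compression of an irreducible representation $\Theta$ of $\fA$ to the range of $\Theta(P)$. The spectrum of the image of $T(a)$ is then $\Sigma_\Theta(a,1)$, and the center of $\Theta(\fA)$ consists of scalars.

(b) Suppose $\Sigma_\xi(a,b)$ is disconnected. By Lemmas~\ref{le:split} and~\ref{le:Liouville}(a), there is a characteristic function $\chi$, different from $0$ and $1$ modulo $\cJ_\xi$, such that $N(e^{is\chi})$ is locally invertible at $\xi$ for all real $s$. By Lemma~\ref{le:persist}, these operators are invertible modulo $\cJ_U$ for some closed neighborhood $U$ of $\xi$. So $\chi$ is a period of the quotient map into $\Lambda/\cJ_U$. Lemma~\ref{le:Liouville}(b) gives $\chi P-P\chi I\in\cJ_U$.

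Take $c\in\cC$ vanishing outside $U$ with $c(\xi)=1$. By \eqref{eq:cutoff}, $c\chi$ commutes with $P$ modulo $\cK$. By Lemmas~\ref{le:QC} and~\ref{le:SO}, $c\chi\in\cC$. Thus the idempotent $\chi I+\cJ_\xi=c\chi I+\cJ_\xi$ is a scalar, a contradiction.
\end{proof}

\subsection{Every continuum is a local spectrum}

\begin{proof}[Proof of Theorem~\ref{th:circle}(c)]
For $f\in L^\infty$ and $K\in\cK$, the operators $\zeta^{-n}(fP+K)\zeta^nI$ converge strongly to $fI$ as $n\to+\infty$. Hence
\begin{equation}\label{eq:essnorm}
\operatorname{dist}(fP,\cK)\ge\|f\|_\infty.
\end{equation}

We first check that for $a\in SO_t$ the local spectrum at $t$ is the set of cluster values of $a$ at $t$. If $\lambda$ is not a cluster value, take $c\in C(\mT)$ with small support and equal to $1$ near $t$. Then $c/(a-\lambda)\in SO_t$, and by Lemma~\ref{le:QC} the operator $N(c/(a-\lambda))$ is a local inverse of $N(a-\lambda)$.

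Suppose that $\lambda$ is a cluster value and $N(a-\lambda)$ is locally invertible. By Lemma~\ref{le:persist} and \eqref{eq:cutoff}, there are $B\in\Lambda$ and a continuous function $0\le c\le1$, equal to $1$ near $t$, such that $BN(a-\lambda)cI-cI\in\cK$. For $\eps>0$ put
\[
f:=c\cdot\max(0,1-|a-\lambda|/\eps)\in SO_t.
\]
Then $\|f\|_\infty=1$ and $fP-B(a-\lambda)fP\in\cK$. By \eqref{eq:essnorm}, $1\le\eps\|B\|\,\|P\|$, which is false for small $\eps$.

Taking $a=0$, we see in particular that $P\notin\cJ_t$. So every local spectrum at $t$ is the spectrum of an element of a nonzero unital Banach algebra, namely the corner of $\Lambda/\cJ_t$ cut out by $P$. It is therefore nonempty and compact. It is connected by Theorem~\ref{th:main}.

Conversely, let $\Sigma\subset\mC$ be nonempty, compact and connected. For each $n$, choose a finite chain of points of $\Sigma$ with steps shorter than $1/n$ that is $1/n$-dense in $\Sigma$ and begins where the previous chain ends. Let $\rho:[0,\infty)\to\mC$ traverse the resulting polygonal path with speed tending to zero. Then $a(\tau):=\rho(\log(2/|\tau-t|))$ belongs to $SO_t$, and its set of cluster values at $t$ is $\Sigma$.
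\end{proof}

\section{Singular integral operators with shifts}\label{sec:shift}

\subsection{Conformal gluing}
We use the classical idea of removing a shift by conformal gluing; see \cite{L}. Let $\alpha$ be an increasing bi-Lipschitz homeomorphism of $\mR$. Since $\alpha$ is quasisymmetric, the sewing theorem \cite[Chap.~II, \S7]{LV} gives a quasicircle $\Gamma$, necessarily of zero area, and conformal maps $\omega_\pm$ of the upper and lower half-planes onto its complementary domains $D_\pm$, such that
\[
\omega_+\circ\alpha=\omega_-=:\omega\quad\text{on }\mR\cup\{\infty\}.
\]
We normalize by $\omega_+(i)=0$ and $\omega_-(-i)=\infty$.

Put $H^p_\pm:=P_\pm L^p(\mR)$. With respect to the pairing $\int fv\,dx$, the annihilator of $H^p_-$ is $H^q_-$. Nonzero functions in these spaces are nonzero a.e.

\begin{lemma}\label{le:gluing}
Suppose $N_\alpha(a)$ is Fredholm on $L^p(\mR)$ for at least one $a\in L^\infty(\mR)$. Then there are an invertible $a_0\in L^\infty(\mR)$, a measure $\mu$ on $\Gamma$, a Cauchy projection $P$ on $L^p(\mu)$, and an isometric isomorphism $\Psi:L^p(\mu)\to L^p(\mR)$ such that $N_\alpha(a_0)$ is invertible and
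\begin{equation}\label{eq:gluing}
N_\alpha(a)=\Psi\,N\big((a/a_0)\circ\omega^{-1}\big)\,\Psi^{-1}N_\alpha(a_0)\qquad\text{for all }a\in L^\infty(\mR).
\end{equation}
\end{lemma}

\begin{proof}
Invertible functions are dense in $L^\infty(\mR)$, so $N_\alpha(a_0)$ is Fredholm for some invertible $a_0$. Put
\[
Y_+:=a_0W_\alpha H^p_+,\qquad Y_-:=H^p_-.
\]
Up to an isomorphism, $N_\alpha(a_0)$ is the addition map $Y_+\times Y_-\to L^p(\mR)$. If $r\in\cR$ is bounded in $D_\pm$, then $r(\omega)Y_\pm\subset Y_\pm$. The subspace $\omega^{\pm1}Y_\pm$ has codimension one in $Y_\pm$, because $\omega_+$ and $1/\omega_-$ have one simple zero each and are bounded away from zero near the boundary. Multiplying $a_0$ by a power of $\omega$, we can therefore make the index zero.

If $N_\alpha(a_0)$ were not invertible, there would be a nonzero $f\in Y_+\cap Y_-$ and a nonzero $v\in L^q(\mR)$ annihilating $Y_++Y_-$. Then $\int r(\omega)fv\,dx=0$ for every $r=r_++r_-\in\cR$, so $fv=0$. This is impossible, since $f\in H^p_-$ and $v\in H^q_-$. Hence $L^p(\mR)=Y_+\oplus Y_-$.

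Let $f_0$ be the $Y_+$-component of an element of $\omega Y_-\setminus Y_-$. Then $0\ne f_0\in Y_+\cap\omega Y_-$, so $f_0\ne0$ a.e. Let $\mu$ be the image of $|f_0|^pdx$ under $\omega$, and put $\Psi f:=f_0\cdot(f\circ\omega)$. Define $P$ by requiring $\Psi P\Psi^{-1}$ to be the projection onto $Y_+$ along $Y_-$. Then \eqref{eq:gluing} holds. For $r\in\cR$,
\[
\Psi r_+\in Y_+,\qquad\Psi r_-=\big(\omega\,r_-(\omega)\big)\,\omega^{-1}f_0\in Y_-,
\]
where $\omega^{-1}f_0$ means $f_0/\omega$. This proves (C1).

The equality $P(\zeta r)-\zeta Pr=\res r$ shows that $\res$ extends to a bounded functional on $L^p(\mu)$. Write it as $f\mapsto\int(\Psi f)v\,dx$ with $v\in L^q(\mR)$. This functional is nonzero and vanishes on $\zeta^{-1}X_-$. So $v/\omega$ is a nonzero element of $H^q_-$, whence $v\ne0$ a.e. This proves (C2).
\end{proof}

\subsection{Proof of Theorem~\ref{th:shift}}
Let $J=\mR$. If no operator $N_\alpha(a)$ is Fredholm, both assertions are trivial. Otherwise they follow from \eqref{eq:gluing} and from Theorems~\ref{th:convex} and~\ref{th:main} for the Cauchy projection $P$. For (a), note that $a_0$ has a logarithm in $L^\infty(\mR)$.

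Let $J=\mR_+$. Extend $\alpha$ to $\mR$ by the identity, and extend $a$ by $1$, and $b$ and $g$ by $0$. With respect to $L^p(\mR_+)\oplus L^p(\mR_-)$, each of the extended operators $N_\alpha(e^g)$ and $N_\alpha(a-\lambda b)$, $\lambda\in\mC$, is triangular. Its diagonal entries are the original operator and $I$, so the extension does not affect Fredholmness.

Assertion (a) follows by intersecting convex components with a linear subspace. For (b) it remains to check that the extended operator $N_\alpha(b)$ is not Fredholm. If $0\neq f\in L^p(\mR)$ is supported in $\mR_-$, then the functions $f_n(x):=e^{inx}f(x)$ have constant norm and tend weakly to zero. Also $P_-f_n\to0$ in norm and $bW_\alpha f_n=0$. Hence $N_\alpha(b)f_n\to0$. \qed

\section{Convolution operators}\label{sec:convolution}

\subsection{A common notation}
Let $Y$ be $\ell^p(\mZ)$ or $L^p(\mR)$. In this section $P$ is multiplication by the characteristic function of the nonnegative half-axis, $Y_+:=PY$, and $Y_-:=(I-P)Y$. Let $\cM$ be the commutative algebra of bounded translation invariant operators on $Y$, which we identify with their symbols. The operators in Theorem~\ref{th:convolution} are $T(a):=Pa|_{Y_+}$ with $a\in\cM$.

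On $\ell^p(\mZ)$, let $\zeta\in\cM$ be the forward shift and let $e_0$ be the unit vector at $0$. On $L^p(\mR)$, with the Fourier transform $\int f(y)e^{-ixy}dy$, let $\zeta$ have the symbol $(x+i)/(x-i)$, and let $e_0(y):=\sqrt2\,e^{-y}\chi_{\mR_+}(y)$. In both cases the vectors $e_n:=\zeta^ne_0$, $n\in\mZ$, are orthonormal, and their span is dense for every exponent in $[1,\infty)$. Moreover, $e_n\in Y_+$ for $n\ge0$ and $e_n\in Y_-$ for $n<0$.

We identify $f\in Y$ with the formal series $\sum\langle f,e_n\rangle\zeta^n$. For $r\in\cM$, the series of $re_0$ is the Fourier series of the symbol $r$, regarded as a function of $\zeta\in\mT$. We denote by $r_+$ and $r_-$ its parts with $n\ge0$ and $n<0$.

Laurent polynomials in $\zeta$ are strongly dense in $\cM$. On $\ell^p$ this follows from Fej\'er summation. On $L^p$, convolutions with $L^1$ kernels are strongly dense in $\cM$ by the usual regularization, and convolution with $e_n$ has the symbol $\zeta^n(1-\zeta)/\sqrt2$.

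The next lemma is the known analogue of the Hartman--Wintner and Coburn theorems; see \cite[Chaps.~2 and~9]{BS}. We give a proof covering both cases.

\begin{lemma}\label{le:Coburn}
If $T(b)$ is Fredholm, then $b$ is invertible in $\cM$. If in addition its index is zero, then $T(b)$ is invertible.
\end{lemma}

\begin{proof}
The operator $b$ is the limit operator of $PbP+I-P$ with respect to translations to $+\infty$, and all compact operators have limit operator zero. Hence $b$ is invertible (see \cite[Theorem~4.2]{KKL2}). Its inverse is translation invariant.

Let the index be zero. Then $T(\zeta^{-n}b)$ has index $n$. Its kernel
\[
K_n=\{f\in Y_+:bf\in\zeta^nY_-\}
\]
satisfies $K_n+\zeta K_n\subset K_{n+1}$. If $0\ne f\in K_0$, then $K_n$ contains the linearly independent power series $f,\zeta f,\dots,\zeta^nf$. On the other hand, the closed subspaces $bY_++\zeta^nY_-$ have finite codimension, increase with $n$, and have dense union. So for large $n$ they equal $Y$, and $T(\zeta^{-n}b)$ is onto. Its index is then at least $n+1$, a contradiction.
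\end{proof}

\subsection{Proof of Theorem~\ref{th:convolution}}
Let $\gamma$ be a smooth Jordan curve disjoint from the essential spectrum of $T(a)$. Let $\Omega_1,\Omega_2$ be its interior and exterior, and let $m_1,m_2$ be given by \eqref{eq:m} with $b=1$. We must show that one of the $\Omega_j$ does not meet the essential spectrum.

Let $\kappa$ be the index of $T(a-\lambda)$ on $\gamma$. For $j\in\{1,2\}$ and $\lambda$ in an annular neighborhood of $\gamma$, put $b_\lambda:=\zeta^\kappa m_j(\lambda)$. By Lemma~\ref{le:Coburn}, both $b_\lambda$ and $T(b_\lambda)$ are invertible. Set
\[
r_\lambda:=-b_\lambda^{-1}\partial_\lambda b_\lambda\in\cM,\quad
u_\lambda:=T(b_\lambda)^{-1}e_0,\quad v_\lambda:=b_\lambda u_\lambda,\quad
\Pi_\lambda:=T(b_\lambda)^{-1}Pb_\lambda.
\]
Then $u_\lambda$ is a power series in $\zeta$, and $v_\lambda$ is a power series in $\zeta^{-1}$ with constant term $1$. Consequently, $\Pi_\lambda(\zeta^nu_\lambda)$ equals $\zeta^nu_\lambda$ for $n\ge0$ and $0$ for $n<0$. For a Laurent polynomial $r$ it follows that
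\begin{equation}\label{eq:formal}
\Pi_\lambda(ru_\lambda)=r_+u_\lambda,\qquad b_\lambda(I-\Pi_\lambda)(ru_\lambda)=r_-v_\lambda.
\end{equation}
The products on the right are products of one-sided formal series, so each of their coefficients involves only finitely many coefficients of $r$. By strong density, \eqref{eq:formal} holds for all $r\in\cM$.

Differentiating $u_\lambda$ and $v_\lambda$ and using \eqref{eq:formal}, we get $\partial_\lambda u_\lambda=(r_\lambda)_+u_\lambda$ and $\partial_\lambda v_\lambda=-(r_\lambda)_-v_\lambda$. These are triangular linear systems for the coefficients. Hence, along any path from a point $\lambda_0\in\gamma$,
\begin{equation}\label{eq:exp}
u_\lambda=u_{\lambda_0}\exp\Big(\int_{\lambda_0}^\lambda(r_z)_+\,dz\Big),\qquad
v_\lambda=v_{\lambda_0}\exp\Big(-\int_{\lambda_0}^\lambda(r_z)_-\,dz\Big).
\end{equation}

First take $j=1$. The essential range of $a$ does not meet $\gamma$, and
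\[
\oint_\gamma r_z\,dz=\oint_\gamma(a-z)^{-1}dz=-2\pi i\chi,
\]
where $\chi$ is the characteristic function of $\{a\in\Omega_1\}$. Since $v_\lambda$ is single-valued and invertible as a formal series, \eqref{eq:exp} gives $\exp(2\pi i\chi_-)=1$. The series $\chi_-$ has no constant term, so $\chi_-=0$. As $\chi$ is real, it is constant.

We can therefore choose $j$ so that the essential range of $a$ does not meet $\overline\Omega_j$. Then $m_j$ has an $L^\infty$-valued holomorphic logarithm near $\overline\Omega_j$, and $-\log m_j(\lambda)$ is a primitive of $r_\lambda$. By \eqref{eq:exp}, all coefficients of $u_\lambda$ and of the formal series $1/v_\lambda$ extend holomorphically to $\Omega_j$.

For every polynomial $f$ in $\zeta$ we have $T(b_\lambda)(fu_\lambda)=P(fv_\lambda)$. Taking for $f$ the polynomial part of $\zeta^k/v_\lambda$, we obtain
\[
T(b_\lambda)^{-1}e_k=(\zeta^k/v_\lambda)_+\,u_\lambda\qquad(k\ge0).
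\]
So all matrix entries of $T(b_\lambda)^{-1}$ extend holomorphically to $\Omega_j$. Form the Cauchy integral of $T(b_\lambda)^{-1}$ over $\gamma$, using the variable $(\lambda-\lambda_1)^{-1}$ if $j=2$. It is a holomorphic operator function in $\Omega_j$ whose matrix entries are these extensions. It therefore coincides with $T(b_\lambda)^{-1}$ near $\gamma$. By the identity theorem, it is a two-sided inverse of $T(b_\lambda)$ throughout $\Omega_j$.

Hence $T(a-\lambda)$ is Fredholm for all finite $\lambda\in\Omega_j$, and the essential spectrum is connected. If $\gamma$ is disjoint from the spectrum, then $\kappa=0$, and the same argument shows that $T(a-\lambda)$ is invertible for all finite $\lambda\in\Omega_j$. Thus the spectrum is connected as well. \qed

\end{document}
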